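\documentclass[11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IE}{{\mathbb E}}
\newcommand{\Po}{{\mathtt P}_{\omega}}
\newcommand{\Eo}{{\mathtt E}_{\omega}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{{\mathbf 1}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newcommand{\proof}{\noindent\textit{Proof.} }
\let\phi=\varphi

\newtheorem{theo}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Reversible random walks in a half-space:\\ exact survival asymptotics and conditional quenched CLT}
\author{Claude}
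\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a random walk on $\Z^d$, $d\geq1$, among stationary ergodic conductances with jumps of unbounded range, under the first moment conditions of the annealed invariance principle. For almost every environment, we prove that the probability of staying in a given half-space up to time~$n$ is asymptotic to $V/\sqrt n$, where $V$ is a positive harmonic function, and that the conditioned walk converges to a Brownian meander in that half-space. The underlying theorem holds for every antisymmetric square integrable additive functional of an ergodic reversible Markov chain with nonzero diffusivity. No mixing, spectral gap or rate of convergence is assumed. As a corollary, we obtain the probability of crossing a wide slab and the limit law of the crossing path.
\\[.3cm]\textbf{Keywords:} ergodic environment, unbounded jumps, reversibility, Brownian meander, ladder chain, maximal inequality, crossing time
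\\[.3cm]\textbf{AMS subject classifications:} 60K37, 60F17, 60J05, 60G50
\end{abstract}

\section{Introduction and results}
\label{s_intro}

This paper is about a random walk in a reversible random environment which is required to stay in a half-space up to a large time~$n$. We ask how likely this is, and what the path looks like when it happens. We answer both questions for almost every environment, under the hypotheses of the classical annealed invariance principle \cite{KV,DFGW}.

For sums of centered i.i.d.\ variables with finite variance, the probability is asymptotic to a constant times $n^{-1/2}$, and the conditioned path converges to the Brownian meander \cite{Fel,Igle,Bol}. Denisov, Sakhanenko and Wachtel \cite{DSW} deduced results of this type from the functional CLT for independent increments with different laws. Grama, Lauvergnat and Le Page \cite{GLL} treated Markov walks with a spectral gap and moments of order larger than two. For general stationary increments, Aurzada, Guillotin-Plantard and P\`ene \cite{AGP} bounded the probability from above and below under the stationary law. In a general ergodic environment there is neither a spectral gap nor a rate in the CLT. This is a serious obstacle, because an error $o(1)$ in the CLT says nothing about an event whose probability tends to zero.

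For random conductances, the quenched meander limit was proved by Gallesco and Popov \cite{GP} in dimension one. They assumed that nearest-neighbor conductances are bounded below and that $\omega_{0,y}\leq K/(1+|y|^{3+\beta})$, and they were motivated by Knudsen billiards in random tubes \cite{CPSV2,CPSV3}. Gallesco, Gantert, Popov and Vachkovskaia \cite{GGPV} treated $d\geq2$, for uniformly elliptic nearest-neighbor conductances and a coordinate half-space. Both proofs use a CLT that is uniform over the starting points in a box of diffusive size, and neither gives the exact asymptotics of the probability of the conditioning event.

We now describe the model. Let $\omega=(\omega_{x,y})_{x,y\in\Z^d}$, with $\omega_{x,y}=\omega_{y,x}\geq0$, have a law~$\IP$ which is stationary and ergodic under the shifts $(\theta_z)_{z\in\Z^d}$. Put $C_x=\sum_y\omega_{x,y}$. Under $\Po^z$, the walk $X$ starts from $z$ and has transition probabilities $p_\omega(x,y)=\omega_{x,y}/C_x$. Our assumptions are the following.

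\medskip\noindent
\textbf{Condition I.} $\IE[1/\omega_{0,e_i}]<\infty$ for $i=1,\dots,d$.

\medskip\noindent
\textbf{Condition J.} $\IE\sum_y(1+|y|^2)\,\omega_{0,y}<\infty$.
\medskip

Fix a unit vector $\ell\in\R^d$, and let
\[
\HH=\{z\in\Z^d:\ell\cdot z>0\},\qquad \tau=\inf\{k\geq1:\ell\cdot X_k\leq0\},\qquad\Lambda_n=\{\tau>n\}.
\]
Let $Z^n\in C(\R_+,\R^d)$ be the polygonal interpolation of $k/n\mapsto X_k/\sqrt n$. A Brownian motion $W$ with covariance matrix $\Sigma$, such that $\sigma^2:=\ell\cdot\Sigma\ell>0$, can be written as $W=\sigma^{-1}B\,\Sigma\ell+W^\perp$. Here $B=\ell\cdot W/\sigma$ is a standard Brownian motion, and $W^\perp$ is independent of~$B$. Let $B^+$ be a Brownian meander on $[0,1]$, continued after time~1 with independent Brownian increments, and let $B_3$ be a three-dimensional Bessel process started at~0. Taking both independent of $W^\perp$, we define
\[
W^+=\sigma^{-1}B^+\,\Sigma\ell+W^\perp,\qquad W^\uparrow=\sigma^{-1}B_3\,\Sigma\ell+W^\perp .
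\]

\begin{theo}
\label{T1}
Assume Conditions I and J. There is a deterministic positive definite matrix $\Sigma$ such that, for $\IP$-a.e.\ $\omega$ and every $z\in\HH\cup\{0\}$:
\begin{itemize}
\item[(i)] the limit $V_\omega(z)=\lim_{n\to\infty}\sqrt n\,\Po^z[\Lambda_n]$ exists in $(0,\infty)$, and $V_\omega(z)=\sum_{y\in\HH}p_\omega(z,y)V_\omega(y)$;
\item[(ii)] under $\Po^z[\,\cdot\mid\Lambda_n]$, the process $Z^n$ converges weakly to $W^+$.
\end{itemize}
\end{theo}

The lattice plays almost no role in the proof. Let $(\xi_k)$ be a Markov chain on a standard Borel space $\Xi$, with kernel $Q$ and ergodic invariant probability measure $\mu$. We write $P_x$ and $P_\mu$ for its law with initial state $x$ and with initial distribution $\mu$. Given a measurable $F:\Xi^2\to\R^d$, put
\[
X_n=\sum_{k=1}^nF(\xi_{k-1},\xi_k),\qquad Y_n=\ell\cdot X_n,
\]
and define $\tau$, $\Lambda_n$ and $Z^n$ as above.

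\medskip\noindent
\textbf{Condition R.} The measure $\mu(dx)Q(x,dy)$ is symmetric, $F(x,y)=-F(y,x)$, and $E_\mu|X_1|^2<\infty$. Moreover $\sigma^2=\ell\cdot\Sigma\ell>0$, where $\Sigma$ is the symmetric matrix defined by
\begin{equation}
\label{Sigma}
u\cdot\Sigma u=\inf_{g\text{ bounded}}E_\mu\big[(u\cdot X_1+g(\xi_1)-g(\xi_0))^2\big],\qquad u\in\R^d.
\end{equation}

This is the setting of \cite{DFGW}. It is also the framework used for walks on percolation clusters and for the collision points of a Knudsen billiard with finite mean square flight \cite{CPSV2}.

\begin{theo}
\label{T2}
Assume Condition R. There is a nonnegative $V\in L^2(\mu)$, with $\int V\,d\mu>0$, such that for $\mu$-a.e.\ $x$
\[
\lim_{n\to\infty}\sqrt n\,P_x[\Lambda_n]=V(x),
\]
and $V(x)>0$ if and only if $E_x\tau=\infty$. For $\mu$-a.e.\ $x$ with $V(x)>0$, the process $Z^n$ converges weakly to $W^+$ under $P_x[\,\cdot\mid\Lambda_n]$. If $P_\mu[Y_n=0]=0$ for all $n\geq1$, then
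\begin{equation}
\label{univ}
\int V^2\,d\mu=\frac1\pi .
\end{equation}
\end{theo}

For i.i.d.\ symmetric continuous increments, \eqref{univ} reduces to Sparre Andersen's law $P[\Lambda_n]\sim(\pi n)^{-1/2}$.

The convergence of the paths comes from a statement which does not need reversibility. Its hypotheses concern only the unconditioned walk.

\medskip\noindent
\textbf{Condition IP.} For $\mu$-a.e.\ $x$, the process $Z^n$ converges weakly under $P_x$ to a Brownian motion $W$ with deterministic covariance matrix $\Sigma$, and $\sigma^2=\ell\cdot\Sigma\ell>0$.

\medskip\noindent
\textbf{Condition MI.} There are $\beta>1$ and $K<\infty$ such that, for all $t\geq1$,
\[
\int\sup_{n\geq1}P_x\Big[\max_{k\leq n}|X_k|>t\sqrt n\Big]\,\mu(dx)\leq Kt^{-\beta}.
\]

\begin{theo}
\label{T3}
Assume Conditions IP and MI. For $\mu$-a.e.\ $x$ such that $E_x\tau=\infty$, the sequence $P_x[\Lambda_n]$ is regularly varying with index $-1/2$, and $Z^n$ converges weakly to $W^+$ under $P_x[\,\cdot\mid\Lambda_n]$.
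\end{theo}

The hypothesis $E_x\tau=\infty$ is clearly necessary for this conclusion. We also obtain a version of Corollary~1.1 of \cite{GP} in every dimension, together with the crossing probability. For integer $r$, let $T_r=\inf\{k\geq0:\ell\cdot X_k\geq r\}$ and $\Lambda'_r=\{T_r<\tau\}$. Let $\varrho=\inf\{t:B_3(t)=1/\sigma\}$.

\begin{cor}
\label{Cor}
Assume Conditions I and J. For $\IP$-a.e.\ $\omega$ and every $z\in\HH\cup\{0\}$,
\[
\lim_{r\to\infty}r\,\Po^z[\Lambda'_r]=\sigma\sqrt{\pi/2}\;V_\omega(z),
\]
and under $\Po^z[\,\cdot\mid\Lambda_r']$ the pair $\big(Z^{r^2}(\cdot\wedge T_r/r^2),\,T_r/r^2\big)$ converges in law to $(W^\uparrow(\cdot\wedge\varrho),\varrho)$. Under Condition~R, the same holds for $P_x$ and $V(x)$, for $\mu$-a.e.\ $x$ with $V(x)>0$.
\end{cor}

Two ideas drive the proofs. First, a maximal inequality of Hopf type holds for the walk killed at time $\tau$. It shows that the killed walk spends almost all of its time at states from which the CLT is already accurate, and it replaces the uniform CLT of \cite{GP,GGPV}. Second, in the reversible case both $\sqrt n\,P_x[\Lambda_n]$ and the mean overshoot below zero are bounded in $L^2(\mu)$. This produces an invariant density for the ladder chain, and it excludes a slowly varying correction to $n^{-1/2}$.

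We also need the unconditioned quenched invariance principle under Condition~R. For conductances, the published versions known to us require either $d\leq2$ and nearest-neighbor jumps \cite{Bis}, or higher moments \cite{ADS,BS,BCKW}; see \cite{BPP} for the corresponding question on reversible chains. We therefore prove it together with Condition~MI.

Section~\ref{s_aux} contains the auxiliary results. Theorem~\ref{T3} is proved in Section~\ref{s_T3}, Theorems~\ref{T2} and~\ref{T1} in Section~\ref{s_T2}, and Corollary~\ref{Cor} in Section~\ref{s_cor}. The constants $K_1,K_2$ keep their values throughout. The constants $\gamma,\gamma_1,\dots$ are local to a proof, and $\gamma$ may change from line to line. The constants $c,C$ may also depend on the starting point. Times which are not integers are rounded down.

\section{Auxiliary results}
\label{s_aux}

It is convenient to allow a starting height $a\geq0$. Under $P_{x,a}$ we have $\xi_0=x$, the height is $H_k=a+Y_k$, and $\tau=\inf\{k\geq1:H_k\leq0\}$. Thus $P_{x,0}=P_x$. Put
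\[
p_n=P_{x,a}[\tau>n],\qquad N_n[f]=\sum_{k=0}^{n-1}E_{x,a}[f(\xi_k);\tau>k],\qquad N_n=N_n[1]=E_{x,a}[\tau\wedge n].
\]
When these are viewed as functions of $x$, it is understood that $a=0$. Under $P_\mu$, we extend $(\xi_k)$ to a stationary sequence indexed by $\Z$. We extend $Y$ accordingly, with $Y_0=0$.

\subsection{A maximal inequality for the killed walk}

For $1\leq n\leq\infty$ and $0\leq r\leq\infty$, define
\[
U_{n,r}[f](x)=\sum_{0\leq k<n}E_x[f(\xi_k);\tau>k,\,Y_k\leq r].
\]
Consider the events $L_i=\{0<Y_i\leq Y_l\text{ for }1\leq l\leq i\}$ and the ladder operator
\[
\KK\phi(x)=\sum_{i\geq1}E_x[\phi(\xi_i);L_i].
\]
Cut a path on $\{\tau>k\}$, $k\geq1$, at the last time $i$ at which $Y$ attains its minimum over $[1,k]$. This gives
\begin{equation}
\label{ladder}
U_{n,r}[f](x)=f(x)+\sum_{1\leq i<n}E_x\big[U_{n-i,\,r-Y_i}[f](\xi_i);\,L_i,\,Y_i\leq r\big].
\end{equation}
By stationarity,
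\[
E_\mu[\phi(\xi_i);L_i]=E_\mu[\phi(\xi_0);\,Y_{-i}<0,\ Y_{-l}\geq0\text{ for }0<l<i].
\]
The events on the right are disjoint, so
\begin{equation}
\label{contr}
\int\KK\phi\,d\mu\leq\int\phi\,d\mu\qquad\text{for all }\phi\geq0 .
\end{equation}
This duality is standard in the study of ladder chains, see e.g.\ \cite{Als}. We combine it with Garsia's proof \cite{Gar} of Hopf's inequality.

\begin{lm}
\label{Hopf}
For nonnegative $f\in L^1(\mu)$ and $\lambda>0$,
\[
\mu\Big[\sup_{n<\infty,\ r\leq\infty}\frac{U_{n,r}[f]}{U_{n,r}[1]}>\lambda\Big]\leq\frac1\lambda\int f\,d\mu .
\]
\end{lm}

\proof
Let $g=f-\lambda$ and $G=\max_{n\leq m}\sup_rU_{n,r}[g]$. The function $G$ is measurable by right-continuity in $r$, and it is integrable because $|G|\leq\sum_{k<m}Q^k|g|$. By \eqref{ladder}, $G\leq g+\KK G^+$. Integrating over $\{G>0\}$ and using \eqref{contr}, we get $\int G^+d\mu\leq\int_{G>0}g\,d\mu+\int G^+d\mu$. Hence $\lambda\mu[G>0]\leq\int f\,d\mu$. Now let $m\to\infty$.
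\qed

In particular, if $f_j\downarrow0$ in $L^1(\mu)$, then the supremum in Lemma~\ref{Hopf}, computed for $f_j$, decreases to $0$ almost everywhere.

\subsection{Occupation times and large displacements}
\label{s_occ}

In this subsection we assume Conditions IP and MI. Equip $C(\R_+,\R^d)$ with the metric
\[
{\mathtt d}(f,g)=\sum_{j\geq1}2^{-j}\Big(1\wedge\sup_{[0,j]}|f-g|\Big).
\]
Let $\rho_n(y)$ be the Prokhorov distance between the law of $Z^n$ under $P_y$ and the law of $W$. Put $\delta_R(y)=\sup_{n\geq R}\rho_n(y)$, so that $\delta_R\downarrow0$ $\mu$-a.e. By Strassen's theorem, we can couple $Z^n$ and $W$ so that ${\mathtt d}(Z^n,W)\leq\rho_n(y)$ outside an event of probability at most $\rho_n(y)$. The density of $\min_{[0,s]}\ell\cdot W$ is bounded uniformly in $s\in[1/2,1]$. Therefore, for such $s$, for $h\geq0$, and for every 1-Lipschitz $\Psi$ with $|\Psi|\leq1$,
\begin{equation}
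\label{couple}
\Big|E_y\Big[\Psi(Z^n);\min_{[0,s]}\ell\cdot Z^n>-h\Big]-E\Big[\Psi(W);\min_{[0,s]}\ell\cdot W>-h\Big]\Big|\leq K_1\rho_n(y).
\end{equation}
Fix $q\in(1,\beta\wedge2)$ and put
\[
f_*(y)=\sup_{t>0}\sup_{n\geq1}t^qP_y\Big[\max_{k\leq n}|X_k|>t\sqrt n\Big].
\]
Summing Condition~MI over dyadic $t$ shows that $f_*\in L^1(\mu)$. We call $(x,a)$ \emph{regular} if
\begin{equation}
\label{regular}
N_n\to\infty,\qquad\lim_{R\to\infty}\sup_n\frac{N_n[\delta_R]}{N_n}=0,\qquad\sup_n\frac{N_n[f_*]}{N_n}<\infty .
\end{equation}
By Lemma~\ref{Hopf}, the point $(x,0)$ is regular for $\mu$-a.e.\ $x$ with $E_x\tau=\infty$. For the rest of this subsection $(x,a)$ is a regular point, and $P=P_{x,a}$.

\begin{lm}
\label{growth}
For each $\alpha\in(0,1/2)$ there is $c>0$ such that, for $1\leq m\leq n$,
\[
N_n\geq c\,(n/m)^\alpha N_m\qquad\text{and}\qquad c\,N_n/n\leq p_n\leq N_n/n .
\]
\end{lm}

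\proof
The last inequality holds because $p_n$ is nonincreasing. For the same reason, $N_{3n}\leq3N_n$ and
\begin{equation}
\label{death}
N_m-\frac mnN_n\leq N_m-(N_{n+m}-N_n)=\sum_{k<n}P[k<\tau\leq k+m]\leq N_m .
\end{equation}
We first show that little time is spent at low heights. Namely, there is $\gamma_1$ such that, for all large integers $\lambda$,
\begin{equation}
\label{low}
\limsup_{n\to\infty}\frac1{N_n}\sum_{k<n}P[\tau>k,\,H_k\leq\sqrt n/\lambda]\leq\frac{\gamma_1}\lambda .
\end{equation}
Let $G=\{\delta_R\leq\eta\}$, where $\eta=\eta(\lambda)>0$ is small. By \eqref{regular}, we can choose $R$ so that $N_n[\1_{G^c}]\leq N_n/\lambda$ for all $n$. Put $I_j=(2^j,2^{j+1}]$, and let $m=4^j\geq R$. For $\lambda^2m\leq l<2\lambda^2m$, define
\[
\mathcal A_l=\{H_i>0\text{ for }i\leq m,\quad H_i>2^{j+1}\text{ for }m\leq i\leq l,\quad H_l\in\lambda I_j\}.
\]
Consider a Brownian motion of variance $\sigma^2$ started in $(1,2]$. With probability bounded below, it stays above $1/2$ up to time $1$ and is in $[4,5]$ at that time. By the reflection principle, it then has probability at least a constant times $1/\lambda$ to stay above $3$ up to time $l/m$ and to end in $[5\lambda/4,7\lambda/4]$. If $\eta$ is small enough, the coupling at time scale $m$ gives
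\[
P_{y,h}[\mathcal A_l]\geq\gamma_2/\lambda\qquad\text{for }y\in G,\ h\in I_j,
\]
where $\gamma_2>0$ does not depend on $\lambda$.

Suppose that $\lambda^2m\leq n$. Count the pairs $(k,k+l)$ such that $k<n$, $\tau>k$, $H_k\in I_j$, and the path after time $k$ realizes $\mathcal A_l$. For such a pair, the last time before $k+l$ at which $H\leq2^{j+1}$ belongs to $[k,k+m)$. Hence each $k'<3n$ is the second entry of at most $m$ pairs. Taking expectations,
\[
\lambda^2m\,\frac{\gamma_2}\lambda\sum_{k<n}P[\tau>k,\,\xi_k\in G,\,H_k\in I_j]\leq m\sum_{k'<3n}P[\tau>k',\,H_{k'}\in\lambda I_j].
\]
The intervals $\lambda I_j$ are disjoint. Summing over the $j$ with $R\leq4^j\leq n/\lambda^2$, we obtain
\[
\sum_{k<n}P[\tau>k,\,\xi_k\in G,\,2\sqrt R<H_k\leq\sqrt n/\lambda]\leq\frac{3N_n}{\gamma_2\lambda}.
\]
We may assume that $K_1\eta\leq1/4$. By \eqref{couple}, there is then an $L$ such that $P_{y,h}[\tau\leq L]\geq1/2$ for $y\in G$ and $h\leq2\sqrt R$. By \eqref{death}, these states contribute at most $2N_L=o(N_n)$ to the sum in \eqref{low}. This proves \eqref{low}.

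Now fix $\alpha'\in(\alpha,1/2)$ and a large integer $b$. Put $\lambda=\lfloor b^{\alpha'}\rfloor$ and $n=bm$. If $h>\sqrt n/\lambda$, then $h>b^{1/2-\alpha'}\sqrt m$. So \eqref{couple} and the Gaussian tail bound give $P_{y,h}[\tau\leq m]\leq1/\lambda+K_1\delta_m(y)$. Using \eqref{death}, \eqref{low} and \eqref{regular}, we get
\[
\limsup_{m\to\infty}\frac{N_m}{N_{bm}}\leq\frac1b+\frac{\gamma_1+1}\lambda<b^{-\alpha}
\]
when $b$ is large enough. Iterating this bound gives the first claim. For large $n$ we also have $(b-1)np_n\geq N_{bn}-N_n\geq(b^\alpha-1)N_n$. Since $p_n>0$ for all $n$, the second claim follows.
\qed

\begin{lm}
\label{jump}
There is $C$ such that, for all $m\geq1$ and $u>0$,
\[
P\Big[\max_{k\leq\tau\wedge m}|X_k|>u\Big]\leq C\,(\sqrt m/u)^q\,p_m .
\]
Moreover, for every $\eps>0$,
\begin{equation}
\label{nojump}
\lim_{\delta\to0}\limsup_{n\to\infty}\frac1{p_n}P\Big[\max_{k\leq\tau\wedge\delta n}|X_k|>\eps\sqrt n\Big]=0 .
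\end{equation}
\end{lm}

\proof
Since $q>1$, we can choose $\alpha<1/2$ and $\beta'>0$ such that $\kappa:=q/2-1+\alpha-q\beta'>0$. For $1\leq2^j\leq m$, put $u_j=(1-2^{-\beta'})(2^j/m)^{\beta'}u$, so that $\sum_ju_j\leq u$. The event in the first claim is contained in the union of the events
\[
\mathcal B_j=\Big\{\tau>2^j-1,\ \max_{2^j\leq k<2^{j+1}}|X_k-X_{2^j-1}|>u_j\Big\}.
\]
For each $0\leq i<2^j$, on $\mathcal B_j$ we have $\tau>i$ and $\max_{l\leq2^{j+1}}|X_{i+l}-X_i|>u_j/2$. Apply the Markov property at time $i$, and average over $i$. By \eqref{regular} and Lemma~\ref{growth},
\[
P[\mathcal B_j]\leq\gamma\,\frac{N_{2^j}[f_*]}{2^j}\Big(\frac{2^{j/2}}{u_j}\Big)^q\leq C\,p_m\Big(\frac{\sqrt m}u\Big)^q\Big(\frac{2^j}m\Big)^\kappa .
\]
Summing over $j$ proves the first claim. Lemma~\ref{growth} also gives $p_{\delta n}\leq C\delta^{\alpha-1}p_n$ for large $n$. Hence the upper limit in \eqref{nojump} is at most $C\eps^{-q}\delta^{q/2+\alpha-1}$, which tends to $0$ with $\delta$.
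\qed

\subsection{Displacement of a reversible chain}

In the next two subsections we assume Condition~R. Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the inner product and the norm of $L^2(\mu(dx)Q(x,dy))$, and let $\|\cdot\|_2$ be the norm of $L^2(\mu)$. For a real antisymmetric function $A(x,y)$ and a function $g(x)$, put
\[
\dv A(x)=\int A(x,y)\,Q(x,dy),\qquad\Gamma_A(x)=\int A(x,y)^2\,Q(x,dy),\qquad\nabla g(x,y)=g(y)-g(x).
\]
Then
\begin{equation}
\label{ibp}
\langle A,\nabla g\rangle=-2\int g\dv A\,d\mu,\qquad\|\nabla g\|^2=2\int g\,(I-Q)g\,d\mu .
\end{equation}
We will use the following consequence of the forward--backward martingale decomposition \cite{LZ}:
\begin{equation}
\label{LZ}
E_\mu\max_{k\leq n}\phi(\xi_k)^2\leq\gamma\big(\|\phi\|_2^2+n\|\nabla\phi\|^2\big).
\end{equation}
To check it, put $\psi=Q\phi-\phi$, $d_i=\phi(\xi_i)-Q\phi(\xi_{i-1})$ and $d_i^*=\phi(\xi_{i-1})-Q\phi(\xi_i)$. Then
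\[
2\phi(\xi_k)-2\phi(\xi_0)=\sum_{i=1}^k(d_i-d_i^*)+\psi(\xi_0)-\psi(\xi_k).
\]
The $d_i$ and the $d_i^*$ are forward and backward martingale differences. Their $L^2$ norms, and that of $\psi$, are at most $\|\nabla\phi\|$. So \eqref{LZ} follows from Doob's inequality.

The next proof uses the resolvent method of \cite{KV}, with a weight given by the local second moment of the jumps. A weight of this kind appears as a time change in \cite{BCKW}.

\begin{lm}
\label{maxrev}
There is a universal constant $K_2$ with the following property. For every real antisymmetric $A$ and every $t>0$, the sums $S_k=\sum_{i=1}^kA(\xi_{i-1},\xi_i)$ satisfy
\[
\int\sup_{n\geq1}P_x\Big[\max_{k\leq n}|S_k|>t\sqrt n\Big]\mu(dx)\leq K_2\big(\|A\|/t\big)^{4/3}.
\]
\end{lm}

\proof
We may assume that $\|A\|=1$ and $t\geq1$, and restrict $n$ to the powers of two. All sums over $n$ below run over these values. Put $\kappa=t^{4/3}$ and $w=1+\Gamma_A/\kappa$. Since $|\dv A|\leq\sqrt\kappa\,w$, the contraction principle gives a unique $v=v_n\in L^\infty(\mu)$ such that
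\[
n^{-1}wv+(I-Q)v=\dv A .
\]
Put $a_n=n^{-1}\int wv_n^2\,d\mu$. The operator $\mathcal L=w^{-1}(I-Q)$ is self-adjoint and nonnegative on $L^2(w\mu)$, and $v=(n^{-1}+\mathcal L)^{-1}b$ with $b=w^{-1}\dv A$. By \eqref{ibp}, $(b,\phi)^2\leq(\phi,\mathcal L\phi)$ in this space, for every $\phi$. Hence the spectral measure $\mathfrak m$ of $b$ satisfies $\int s^{-1}\mathfrak m(ds)\leq1$, and
\begin{equation}
\label{square}
\sum_na_n=\int\sum_n\frac{ns}{(1+ns)^2}\,\frac{\mathfrak m(ds)}s\leq4 .
\end{equation}

Let $\tilde A=A+\nabla v$, so that $\dv\tilde A=wv/n$. Put
\[
\bar v(x,y)=v(x)+v(y),\qquad\vartheta(x,y)=v(x)^2+v(x)v(y)+v(y)^2.
\]
Then $\nabla(v^3)=\vartheta(\tilde A-A)$ and $\frac34\bar v^2\leq\vartheta\leq\frac32(v(x)^2+v(y)^2)$. Applying \eqref{ibp} to $\tilde A$ and $v^3$ gives
\[
\langle\tilde A,\vartheta\tilde A\rangle+\frac2n\int wv^4d\mu=\langle\tilde A,\vartheta A\rangle\leq\frac12\langle\tilde A,\vartheta\tilde A\rangle+\frac12\langle A,\vartheta A\rangle .
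\]
Also $\langle A,\vartheta A\rangle\leq3\int v^2\Gamma_A\,d\mu\leq3\kappa na_n$. Since $\nabla(v^2)=\bar v(\tilde A-A)$, it follows that
\begin{equation}
\label{L4}
\|\bar v\tilde A\|^2\leq4\kappa na_n,\qquad\|\nabla(v^2)\|^2\leq16\kappa na_n,\qquad\|v^2\|_2^2\leq\kappa n^2a_n .
\end{equation}

Now write
\[
S_k=M_k+v(\xi_0)-v(\xi_k)+\frac1n\sum_{i<k}(wv)(\xi_i),
\]
where $M$ is the martingale with increments $\tilde A(\xi_{i-1},\xi_i)-\dv\tilde A(\xi_{i-1})$. If $\max_{k\leq n}|S_k|>t\sqrt n$, then one of the following three events occurs:
\[
\Big\{\sup_m\frac1m\sum_{i<m}\Gamma_A(\xi_i)>\kappa\Big\},\qquad\Big\{\max_{k\leq n}|v_n(\xi_k)|>\frac{t\sqrt n}8\Big\},\qquad\Big\{\max_{k\leq n}|M_k|>\frac{t\sqrt n}2\Big\}.
\]
The first event does not depend on $n$, and its $P_\mu$-probability is at most $1/\kappa$ by the maximal ergodic theorem. For the second, apply \eqref{LZ} to $\phi=v^2$ and use \eqref{L4} and \eqref{square}. The sum over $n$ of the $P_\mu$-probabilities is at most $\gamma\kappa t^{-4}$.

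By Doob's inequality, the $P_x$-probability of the third event is at most $4t^{-2}\bar Q_n\Gamma_{\tilde A}(x)$, where $\bar Q_n=n^{-1}\sum_{i<n}Q^i$. We have $\nabla v(x,y)=\bar v(x,y)-2v(x)$ and $v\dv\tilde A\geq0$. Therefore
\[
\Gamma_{\tilde A}(x)=\int\tilde A\,(A+\nabla v)\,Q(x,dy)\leq\tfrac12\Gamma_{\tilde A}(x)+\tfrac12\Gamma_A(x)+\dv(\bar v\tilde A)(x),
\]
that is, $\Gamma_{\tilde A}\leq\Gamma_A+2\dv(\bar v\tilde A)$. For $\phi\in L^2(\mu)$, \eqref{ibp} gives
\[
\|\nabla\bar Q_n\phi\|^2=\frac2n\int\bar Q_n\phi\,(I-Q^n)\phi\,d\mu\leq\frac4n\|\phi\|_2^2.
\]
By duality and \eqref{L4}, $\|\bar Q_n\dv(\bar v\tilde A)\|_2^2\leq n^{-1}\|\bar v\tilde A\|^2\leq4\kappa a_n$. So the supremum over $n$ of the $P_x$-probability of the third event is at most
\[
1\wedge\Big(4t^{-2}\sup_n\bar Q_n\Gamma_A(x)\Big)+8t^{-2}\Big(\sum_n\big(\bar Q_n\dv(\bar v\tilde A)(x)\big)^2\Big)^{1/2}.
\]
By Hopf's inequality $\mu[\sup_n\bar Q_n\Gamma_A>s]\leq1/s$ and by \eqref{square}, the integral of this function is at most $\gamma t^{-2}(1+\log t+\sqrt\kappa)$. Since $\kappa=t^{4/3}$, all three contributions are at most $\gamma t^{-4/3}$.
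\qed

\begin{prop}
\label{RtoIP}
Condition~R implies Conditions IP and MI, with $\Sigma$ given by \eqref{Sigma}.
\end{prop}

\proof
Condition~MI follows by applying Lemma~\ref{maxrev} to the coordinates of $F$. Write $F=\Phi+\chi$, where each coordinate of $\chi$ is the orthogonal projection of that coordinate of $F$ on the closure of $\{\nabla g:g\text{ bounded}\}$. By \eqref{ibp}, $\dv\Phi=0$. Hence the sums of $\Phi(\xi_{i-1},\xi_i)$ form a martingale with stationary ergodic increments, whose covariance matrix is $\Sigma$. By the ergodic theorem, the normalized predictable bracket converges to $\Sigma$ and the conditional Lindeberg condition holds, $P_x$-a.s.\ for $\mu$-a.e.\ $x$. The martingale functional CLT \cite[Chapter~4]{HH} gives convergence of this part to $W$ under $P_x$.

Let $S$ be the sums associated with a coordinate $\chi_j$ of $\chi$. For bounded $g$, the sums associated with $\nabla g$ are bounded. So Lemma~\ref{maxrev} gives
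\[
\int\limsup_{n\to\infty}P_x\Big[\max_{k\leq n}|S_k|>\eps\sqrt n\Big]\mu(dx)\leq K_2\big(2\|\chi_j-\nabla g\|/\eps\big)^{4/3}.
\]
The right-hand side can be made arbitrarily small. Thus the contribution of $\chi$ is negligible for $\mu$-a.e.\ $x$.
\qed

\subsection{Minima and overshoots of a reversible walk}
\label{s_minima}

To break ties, let $(u_k)_{k\in\Z}$ be i.i.d.\ uniform labels on $[0,1]$, independent of the stationary chain. Write $j\prec k$ if $(Y_j,u_j)$ is smaller than $(Y_k,u_k)$ in the lexicographic order. Given $(\xi_0,u_0)$, the sequences $(\xi_k,Y_k,u_k)_{k\geq0}$ and $(\xi_{-k},Y_{-k},u_{-k})_{k\geq0}$ are independent, and by Condition~R they have the same law.

Let $j^-<j<j^+$ be the indices closest to $j$ on each side such that $j^\pm\prec j$. They exist almost surely, since $P_\mu[\min_{k\leq n}Y_k<0]\to1$ by Proposition~\ref{RtoIP}. Put $O_j=Y_j-Y_{j^+}\geq0$. For bounded $g$, put $\phi_k=Y_k+g(\xi_k)$, and define
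\begin{align*}
\bar p_n(x,u)&=P_\mu[0\prec k\text{ for }1\leq k\leq n\mid\xi_0=x,u_0=u],\\
m_g(x,u)&=E_\mu[\phi_0-\phi_{0^+}\mid\xi_0=x,u_0=u].
\end{align*}
Note that $\bar p_n(x,u)\geq p_n(x)$. Integrals and norms of functions of $(x,u)$ are taken with respect to $\mu(dx)\,du$.

\begin{lm}
\label{minima}
We have
\begin{gather}
\sum_{j=0}^n\int\bar p_j\bar p_{n-j}=1,\qquad\|p_n\|_2\leq\|\bar p_n\|_2\leq(n+1)^{-1/2},\label{SA}\\
\|m_g\|_2^2\leq\tfrac12E_\mu\big[(\phi_1-\phi_0)^2\big],\label{over}\\
\liminf_{n\to\infty}n^{-1/2}\int N_n\,d\mu>0.\label{nondeg}
\end{gather}
\end{lm}

For symmetric i.i.d.\ increments, \eqref{SA} and \eqref{over} correspond to Sparre Andersen's identity and to the formula for the product of the mean ladder heights \cite{Fel}.

\medskip
\proof
The probability that $j$ is the $\prec$-minimum of $\{0,\dots,n\}$ equals $\int\bar p_j\bar p_{n-j}$. This gives the identity in \eqref{SA}. The bound follows because $\bar p_j\bar p_{n-j}\geq\bar p_n^2$.

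To prove \eqref{over}, start from the list $0,1,\dots,n$. Delete all $j$ with $0\leq j^-<j^+\leq n$, one at a time, in decreasing $\prec$-order. When $j$ is deleted, its neighbors in the current list are $j^-$ and $j^+$. Indeed, these two are still present, and every other index between them has already been deleted. The deletion decreases the sum of the squared increments of $\phi$ along the list by
\[
(\phi_j-\phi_{j^-})^2+(\phi_{j^+}-\phi_j)^2-(\phi_{j^+}-\phi_{j^-})^2=2\Pi_j,\qquad\text{where }\ \Pi_j=(\phi_j-\phi_{j^-})(\phi_j-\phi_{j^+}).
\]
The final sum is nonnegative, so
\[
2\sum_j\Pi_j\1\{0\leq j^-<j^+\leq n\}\leq\sum_{k=1}^n(\phi_k-\phi_{k-1})^2 .
\]
Take expectations, divide by $n$, and let $n\to\infty$. For $g=0$ the terms are nonnegative, and we obtain $2E_\mu\Pi_0\leq E_\mu Y_1^2$. Conditioning on $(\xi_0,u_0)$ gives $E_\mu\Pi_0=\|m_0\|_2^2$. In particular $O_0$ is integrable. Hence $\Pi_0$ is integrable for every bounded $g$, and the same argument proves \eqref{over} in general.

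Call $k\geq0$ a record if $k\prec l$ for all $0\leq l<k$. Then
\begin{equation}
\label{records}
-\min_{0\leq k\leq n}Y_k\leq\sum_{k<n}O_k\1\{k\text{ is a record}\}.
\end{equation}
Given $(\xi_k,u_k)$, the event that $k$ is a record has probability $\bar p_k(\xi_k,u_k)$ and is independent of $O_k$. Fix $\lambda>0$, and put $m^\lambda=E_\mu[O_0\1\{O_0>\lambda\}\mid\xi_0,u_0]$. By \eqref{SA}, the terms of \eqref{records} with $O_k>\lambda$ have total expectation at most $2\sqrt n\,\|m^\lambda\|_2$.

If $k$ is a record and $O_k>0$, then $Y_{k^+}<Y_l$ for all $0\leq l<k^+$. So the expected number of such records $k<n$ is at most
\[
1+\sum_{k=1}^{n-1}P_\mu[Y_k<Y_l\text{ for all }0\leq l<k]=\int N_n\,d\mu,
\]
by time reversal. On the other hand, Proposition~\ref{RtoIP} and Fatou's lemma give
\begin{equation}
\label{Emin}
\liminf_{n\to\infty}n^{-1/2}E_\mu\Big[-\min_{0\leq k\leq n}Y_k\Big]\geq\sigma\sqrt{2/\pi}.
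\end{equation}
Therefore
\[
\lambda\liminf_{n\to\infty}n^{-1/2}\int N_n\,d\mu\geq\sigma\sqrt{2/\pi}-2\|m^\lambda\|_2 .
\]
Since $m^\lambda\leq m_0\in L^2$, we have $\|m^\lambda\|_2\to0$ as $\lambda\to\infty$. This proves \eqref{nondeg}.
\qed

\section{Proof of Theorem~\ref{T3}}
\label{s_T3}

We restart the walk at an early time, and we average over that time. Lemma~\ref{jump} shows that the walk has not yet moved far, and \eqref{regular} shows that the CLT from the new state is accurate. Theorem~\ref{T3} follows from Lemma~\ref{Hopf} and the next statement.

\begin{prop}
\label{main}
Assume Conditions IP and MI, and let $(x,a)$ be regular. Then $Z^n$ converges weakly to $W^+$ under $P_{x,a}[\,\cdot\mid\tau>n]$. Moreover, $p_n$ is regularly varying with index $-1/2$, and $N_n\sim2np_n$.
\end{prop}

\proof
Write $P=P_{x,a}$. Let $\Psi$ be 1-Lipschitz, with $|\Psi|\leq1$ and $E\Psi(W^+)=0$. For the first claim, it suffices to show that $E[\Psi(Z^n);\tau>n]=o(p_n)$.

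For a path $f$, put $D_sf(t)=f((t-s)^+)$. The map $D_s$ is 1-Lipschitz. Let
\[
\mathcal A_{s,h}=\Big\{\min_{[0,1-s]}\ell\cdot W>-h\Big\}.
\]
By \cite[Theorem~2.1]{DIM}, a standard Brownian motion conditioned to stay above $-h$ on $[0,1]$ converges weakly to the meander as $h\downarrow0$. By scaling, the law of $D_sW$ given $\mathcal A_{s,h}$ tends to the law of $W^+$ as $(s,h)\to(0,0)$ with $h>0$. Thus, for $\eta\in(0,1/2)$, there is $\eps\in(0,\eta)$ such that
\begin{equation}
\label{brown}
\big|E[\Psi(D_sW);\mathcal A_{s,h}]\big|\leq\eta P[\mathcal A_{s,h}]\qquad\text{for }0\leq s\leq\eps,\ 0<h\leq2\eps .
\end{equation}
By \eqref{nojump}, we can choose $\delta\in(0,\eps)$ such that, with $m=\lfloor\delta n\rfloor$ and $n$ large,
\begin{equation}
\label{early}
P\Big[\max_{l\leq\tau\wedge m}|X_l|>\eps\sqrt n\Big]\leq\eta p_n .
\end{equation}
For $1\leq k\leq m$, put
\[
\mathcal G_k=\Big\{\tau>k,\ \max_{l\leq k}|X_l|\leq\eps\sqrt n\Big\},\qquad Z^{n,k}(t)=Z^n(t+k/n)-Z^n(k/n).
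\]
On $\mathcal G_k$ we have ${\mathtt d}(Z^n,D_{k/n}Z^{n,k})\leq\eps$. For large $n$, we also have $0<H_k/\sqrt n\leq2\eps$ there. By \eqref{early},
\[
\big|E[\Psi(Z^n);\tau>n]\big|\leq2\eta p_n+\big|E[\Psi(D_{k/n}Z^{n,k});\mathcal G_k,\tau>n]\big| .
\]
Apply the Markov property at time $k$. Then use \eqref{couple} for $\Psi\circ D_{k/n}$, then \eqref{brown}, and finally \eqref{couple} for the constant function $1$. This bounds the last term by
\[
\eta P[\mathcal G_k,\tau>n]+2K_1E[\rho_n(\xi_k);\tau>k].
\]
Averaging over $k=1,\dots,m$, we arrive at
\[
\big|E[\Psi(Z^n);\tau>n]\big|\leq3\eta p_n+\frac{2K_1}m\,N_n[\delta_n].
\]
By \eqref{regular} and Lemma~\ref{growth}, the last term is $o(N_n/n)=o(p_n)$. Since $\eta$ is arbitrary, the weak convergence follows.

Recall that $P[B^+(1)>s]=e^{-s^2/2}$. For $t>1$, the weak convergence and the reflection principle give
\[
\frac{p_{tn}}{p_n}\longrightarrow P\Big[\min_{[1,t]}B^+>0\Big]=P\big[\sqrt{t-1}\,|B(1)|<B^+(1)\big]=Ee^{-(t-1)B(1)^2/2}=t^{-1/2},
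\]
where $B$ is independent of $B^+$. The relation $N_n\sim2np_n$ then follows from Karamata's theorem.
\qed

\section{Proof of Theorems~\ref{T2} and~\ref{T1}}
\label{s_T2}

\subsection{Reversible chains}

Assume Condition~R, and let $\CC=\{x:E_x\tau=\infty\}$. By Proposition~\ref{RtoIP}, Proposition~\ref{main} applies to $(x,0)$ for a.e.\ $x\in\CC$. It remains to remove the slowly varying factor from $p_n$. We do this by computing the time spent below height $r$ in two ways. Write $U_r=U_{\infty,r}$.

\begin{prop}
\label{ratio}
There is $\gamma_1\in(0,\infty)$ such that, for every nonnegative $f\in L^1(\mu)$ and a.e.\ $x\in\CC$,
\[
\lim_{r\to\infty}\frac{U_r[f](x)}{r^2p_{r^2}(x)}=\gamma_1\int f\,d\mu .
\]
\end{prop}

\proof
We start with $f=1$. By Proposition~\ref{main}, for each $T>0$,
\[
\frac{U_{Tr^2,r}[1]}{r^2p_{r^2}}\longrightarrow\int_0^Tt^{-1/2}\big(1-e^{-1/(2\sigma^2t)}\big)\,dt .
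\]
The times $k\leq\eps r^2$ cause no problem here, since $N_{\eps r^2}\sim2\sqrt\eps\,r^2p_{r^2}$. Let $\gamma_1$ be the integral over $(0,\infty)$, which is finite.

To handle the times $k\geq Tr^2$, let $G=\{\delta_R\leq1/(4K_1)\}$. By \eqref{couple}, there is an integer $L$, depending only on $\sigma$, such that $P_{y,h}[\tau\leq Lr^2]\geq1/2$ whenever $y\in G$, $h\leq r$ and $r^2\geq R$. Hence
\[
\sum_{k\geq Tr^2}P_x[\tau>k,\,Y_k\leq r,\,\xi_k\in G]\leq2\sum_{k\geq Tr^2}(p_k-p_{k+Lr^2})\leq2Lr^2p_{Tr^2}\sim\frac{2L}{\sqrt T}\,r^2p_{r^2}.
\]
Given $\eps>0$, Lemma~\ref{Hopf} allows us to choose $R=R(x)$ so that $U_{n,r}[\1_{G^c}]\leq\eps U_{n,r}[1]$ for all $n<\infty$ and all $r$. Therefore
\[
(1-\eps)U_{n,r}[1]\leq U_{Tr^2,r}[1]+2Lr^2p_{Tr^2}.
\]
Let $n\to\infty$, then $r\to\infty$, and finally $T\to\infty$ and $\eps\to0$. This proves the claim for $f=1$. In particular, $U_r[1]$ is finite and regularly varying with index~$1$.

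It remains to show that $U_r[f]/U_r[1]\to\int f\,d\mu$. By Lemma~\ref{Hopf}, the set of $f\in L^1(\mu)$ for which this holds a.e.\ on $\CC$ is a closed subspace. By ergodicity, the constants and the functions $g-Qg$ with $g$ bounded span a dense subspace. For such $g$,
\[
U_r[g-Qg](x)=E_x\sum_{k<\tau}\1\{Y_k\leq r\}\big(g(\xi_k)-g(\xi_{k+1})\big).
\]
The sum telescopes on each maximal time interval spent at heights at most $r$. So its absolute value is at most $2\|g\|_\infty(1+J_r)$, where $J_r$ is the number of $k<\tau$ with $Y_k\leq r<Y_{k+1}$. With $\psi_s(y)=P_y[Y_1>s]$, we have
\[
E_xJ_r\leq U_r[1]-U_{(1-\eps)r}[1]+U_r[\psi_{\eps r}].
\]
The difference is asymptotic to $\eps U_r[1]$. The last term is $o(U_r[1])$ by Lemma~\ref{Hopf}, because $\psi_s\downarrow0$. Since $\eps$ is arbitrary, $U_r[g-Qg]=o(U_r[1])$.
\qed

\noindent\textit{Proof of Theorem~\ref{T2}.}
By \eqref{SA}, the sequence $N_n/\sqrt n$ is bounded in $L^2(\mu)$. Let $2V$ be a weak limit point. Then $V\geq0$, and $\int V\,d\mu>0$ by \eqref{nondeg}. From \eqref{ladder} we have $N_n\leq1+\KK N_n$. The operator $\KK$ is bounded on $L^1(\mu)$, hence weakly continuous, so $V\leq\KK V$. Together with \eqref{contr}, this gives
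\begin{equation}
\label{inv}
\KK V=V .
\end{equation}
Iterating \eqref{ladder}, we find $U_{\infty,\infty}[V]=\sum_{i\geq0}\KK^iV$. This sum is infinite on $\{V>0\}$ and vanishes on $\{V=0\}$. The first fact and Lemma~\ref{Hopf} give $\{V>0\}\subset\CC$. The second fact and Proposition~\ref{ratio}, with $f=V$, give the opposite inclusion. Thus $\CC=\{V>0\}$ up to a null set.

By \eqref{inv}, the formula
\[
\hat P_x[\eta_1\in dy,\,\Delta_1\in dh]=\frac{V(y)}{V(x)}\sum_{i\geq1}P_x[L_i,\,\xi_i\in dy,\,Y_i\in dh]
\]
defines a Markov chain $(\eta_i)$ on $\{V>0\}$, with increments $\Delta_i\in(0,\infty)$. For $0\leq\phi\leq1$ we have
\[
\int V(x)\hat E_x\phi(\eta_1)\,\mu(dx)=\int\KK(V\phi)\,d\mu\leq\int V\phi\,d\mu .
\]
The same holds for $1-\phi$, so there is equality. Hence the finite measure $V\mu$ is invariant for $(\eta_i)$, and the sequence $(\Delta_i)$ is stationary under its normalization.

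Let $f_0(y)=V(y)\hat E_y[\Delta_1\wedge1]$ on $\{V>0\}$, and $f_0=0$ elsewhere. Then $0\leq f_0\leq V$ and $\int f_0\,d\mu>0$. Iterating \eqref{ladder} again gives
\[
U_r[f_0](x)=V(x)\,\hat E_x\sum_{i\geq0}(\Delta_{i+1}\wedge1)\,\1\{\Delta_1+\dots+\Delta_i\leq r\}.
\]
The sum is at most $r+1$. By Birkhoff's theorem, after division by $r$ it converges almost surely to $\hat E[\Delta_1\wedge1\mid\mathcal I]/\hat E[\Delta_1\mid\mathcal I]$. Here $\mathcal I$ is the invariant $\sigma$-field, and the quotient is $0$ if the denominator is infinite. By bounded convergence, $U_r[f_0]/r$ has a finite limit a.e.\ on $\CC$. By Proposition~\ref{ratio}, so does $rp_{r^2}$.

Outside $\CC$ we have $p_n=o(1/n)$. So $\sqrt n\,p_n$ converges almost everywhere, and $N_n/\sqrt n$ converges to twice the same limit. A bounded sequence in $L^2$ which converges almost everywhere converges weakly to the same function. Hence the limit of $\sqrt n\,p_n$ is $V$. This proves all the assertions except \eqref{univ}.

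Suppose now that $P_\mu[Y_n=0]=0$ for all $n\geq1$. The labels of Section~\ref{s_minima} then play no role: $\bar p_n=p_n$ and $0^+=\tau$. For a.e.\ $x$,
\[
\liminf_{n\to\infty}\sum_{j=0}^np_j(x)p_{n-j}(x)\geq V(x)^2\int_0^1\frac{dt}{\sqrt{t(1-t)}}=\pi V(x)^2.
\]
So \eqref{SA} and Fatou's lemma give $\|V\|_2^2\leq1/\pi$.

For the converse, the expectation of the right-hand side of \eqref{records} is $\int N_nm_0\,d\mu$. By \eqref{Emin} and the weak convergence of $N_n/\sqrt n$ to $2V$, we get $\int Vm_0\,d\mu\geq\sigma/\sqrt{2\pi}$. Reversing time on $[0,i]$ maps $\{\tau=i\}$ to $L_i$, up to a null event. Hence, for bounded $g$,
\[
\int V(x)E_xg(\xi_\tau)\,\mu(dx)=\int g\,\KK V\,d\mu=\int gV\,d\mu .
\]
Since $m_g(x)=m_0(x)+g(x)-E_xg(\xi_\tau)$, this means that $\int Vm_g\,d\mu=\int Vm_0\,d\mu$. By \eqref{over} and \eqref{Sigma},
\[
\frac\sigma{\sqrt{2\pi}}\leq\|V\|_2\inf_g\|m_g\|_2\leq\|V\|_2\,\frac\sigma{\sqrt2}.
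\]
Thus $\|V\|_2^2\geq1/\pi$, and \eqref{univ} follows.
\qed

\subsection{Random conductances}

\noindent\textit{Proof of Theorem~\ref{T1}.}
Attach i.i.d.\ uniform marks to the sites, and regard them as part of $\omega$. The law of $\omega$ remains ergodic, and almost surely its shifts are all distinct. Let
\[
\xi_k=\theta_{X_k}\omega,\qquad F(\omega,\theta_z\omega)=z,\qquad\mu(d\omega)=\frac{C_0}{\IE C_0}\,\IP(d\omega).
\]
The chain $(\xi_k)$ is reversible with respect to $\mu$. It is ergodic, because nearest-neighbor conductances are positive. The function $F$ is antisymmetric, and it is square integrable by Condition~J. For $u\in\R^d$ and bounded $g$, stationarity and the Cauchy--Schwarz inequality give
\[
u_i^2=\big(\IE[u_i+g(\theta_{e_i}\omega)-g(\omega)]\big)^2\leq\IE[1/\omega_{0,e_i}]\;\IE C_0\;\|u\cdot F+\nabla g\|^2 .
\]
So $\Sigma$ is positive definite, and Condition~R holds. Let $V$ be the function of Theorem~\ref{T2}. We fix $\omega$ in a set of full measure on which that theorem and \eqref{inv} hold for all shifts of $\omega$.

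Every $z\in\HH$ can be reached from $0$ by a nearest-neighbor path which stays in $\HH$ after time $0$: it suffices to make first the steps which increase $\ell\cdot X$. So there is $j=j(z)$ with
\begin{equation}
\label{reach}
\Po^0[\Lambda_j,\,X_j=z]>0 .
\end{equation}
By the ergodic theorem, almost surely $V(\theta_z\omega)>0$ for some $z\in\HH$. For this $z$, we have $\Po^0[\Lambda_{n+j}]\geq c\,p_n(\theta_z\omega)$. Hence $V(\omega)>0$ almost surely.

Put $V_\omega(0)=V(\omega)$, and for $z\in\HH$ put
\[
V_\omega(z)=\sum_{i\geq0}\Eo^z\Big[V(\theta_{X_i}\omega);\ 0<\ell\cdot X_i=\min_{0\leq l\leq i}\ell\cdot X_l\Big]\geq V(\theta_z\omega)>0 .
\]
Cut a path on $\Lambda_n$ at its last minimum, and apply Fatou's lemma. This gives
\begin{equation}
\label{fatou}
\liminf_{n\to\infty}\sqrt n\,\Po^z[\Lambda_n]\geq V_\omega(z).
\end{equation}
For $z\in\HH\cup\{0\}$, the Markov property gives
\[
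\sum_{y\in\HH}p_\omega(z,y)V_\omega(y)=\sum_{i\geq1}\Eo^z\Big[V(\theta_{X_i}\omega);\ 0<\ell\cdot X_i=\min_{1\leq l\leq i}\ell\cdot X_l\Big].
\]
The paths with $\ell\cdot X_i>\ell\cdot z$ contribute $\KK V(\theta_z\omega)=V(\theta_z\omega)$. If $z=0$ there are no other paths, and if $z\in\HH$ the other paths give the terms $i\geq1$ in the definition of $V_\omega(z)$. So the right-hand side equals $V_\omega(z)$, which is the harmonicity stated in~(i).

Iterating this identity, we obtain for every $j\geq1$
\[
\sum_{y\in\HH}\Po^0[\Lambda_j,X_j=y]\,V_\omega(y)=V(\omega)=\lim_{n\to\infty}\sum_{y\in\HH}\Po^0[\Lambda_j,X_j=y]\,\sqrt n\,\Po^y[\Lambda_n].
\]
By \eqref{reach}, each $V_\omega(z)$ is finite. Apply Fatou's lemma and \eqref{fatou} to all terms on the right except the one with $y=z$. This gives $\limsup_n\sqrt n\,\Po^z[\Lambda_n]\leq V_\omega(z)$, and (i) follows.

The point $(\omega,0)$ is almost surely regular. By \eqref{reach}, for $f\geq0$, the quantity $N_n[f]$ at $(\theta_z\omega,\ell\cdot z)$ is at most a constant times $N_{n+j}[f]$ at $(\omega,0)$. By (i), $N_n$ is of order $\sqrt n$ at both points. So \eqref{regular} holds at $(\theta_z\omega,\ell\cdot z)$ as well, and (ii) follows from Proposition~\ref{main}.
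\qed

\section{Proof of Corollary~\ref{Cor}}
\label{s_cor}

In both settings we have a regular point $(x,a)$ at which $\sqrt n\,p_n$ has a positive limit, and we write $P=P_{x,a}$. Let $\mathbf n$ be It\^o's measure of the positive excursions $e$ of $B$, normalized by $\mathbf n[\sup e>h]=1/h$, and let $\zeta$ be the lifetime of $e$. We use three standard facts \cite[Chapter~XII]{RY}:
\begin{itemize}
\item $\mathbf n[\zeta>t]=\sqrt{2/(\pi t)}$;
\item under $\mathbf n[\,\cdot\mid\zeta>\delta]$, the excursion has the law of $\sqrt\delta\,B^+(\cdot/\delta)$, stopped at its first zero after time $\delta$;
\item under $\mathbf n[\,\cdot\mid\sup e>h]$, the excursion up to the hitting time of $h$ has the law of $B_3$ up to the hitting time of $h$.
\end{itemize}
Let $\Psi$ be a bounded continuous function on $C(\R_+,\R^d)\times\R_+$, and let $\Psi_r$ be its value at the pair in the statement. For an excursion $e$ which hits $1/\sigma$ for the first time at time $s$, put
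\[
\bar\Psi(e)=E\,\Psi\big((\sigma^{-1}e\,\Sigma\ell+W^\perp)(\cdot\wedge s),\,s\big),
\]
where the expectation is over $W^\perp$.

Apply Proposition~\ref{main} with $n=\lfloor\delta r^2\rfloor$. The limit process almost surely crosses the level $1/\sigma$ as soon as it hits it, and the same is true of the level $0$ after time $\delta$. So the continuous mapping theorem applies. Since $p_{\delta r^2}/p_{r^2}\to\delta^{-1/2}=\mathbf n[\zeta>\delta]/\mathbf n[\zeta>1]$, it gives
\[
\lim_{r\to\infty}\frac{E[\Psi_r;\Lambda'_r,\,\tau>\delta r^2]}{p_{r^2}}=\frac{\mathbf n[\bar\Psi;\,\sup e>1/\sigma,\,\zeta>\delta]}{\mathbf n[\zeta>1]} .
\]
For large $r$, on the event $\Lambda'_r\cap\{\tau\leq\delta r^2\}$ the walk moves by more than $r/2$ before time $\tau\wedge\delta r^2$. By \eqref{nojump}, the contribution of this event, divided by $p_{r^2}$, vanishes when we let $r\to\infty$ and then $\delta\to0$. Therefore
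\[
\lim_{r\to\infty}\frac{E[\Psi_r;\Lambda'_r]}{p_{r^2}}=\frac{\mathbf n[\bar\Psi;\,\sup e>1/\sigma]}{\mathbf n[\zeta>1]}=\sigma\sqrt{\frac\pi2}\;E\,\Psi\big(W^\uparrow(\cdot\wedge\varrho),\varrho\big).
\]
Taking $\Psi=1$ gives the asymptotics of the crossing probability. Dividing by it gives the convergence in law.
\qed

\end{document}
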